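\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=2.7cm]{geometry}

\newtheorem{theoremalph}{Theorem}
\renewcommand{\thetheoremalph}{\Alph{theoremalph}}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Question}{Question}

\def\RR{{\mathbb R}}
\def\cA{{\cal A}}\def\cN{{\cal N}}\def\cO{{\cal O}}
\def\cR{{\cal R}}\def\cX{{\cal X}}\def\cM{{\cal M}}
\def\e{\varepsilon}
\def\diam{\operatorname{diam}}

\begin{document}

\title{On the topological rigidity of multidimensional Lorenz attractors}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Hyperbolic attractors are structurally stable, and the geometric Lorenz attractor is stable up to two parameters. We show that singular hyperbolic attractors which contain a singularity and whose center-unstable bundle has dimension at least three behave in the opposite way.

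Any orbit equivalence between two generic smooth attractors of this kind preserves all the multipliers, stable and unstable, of all the periodic orbits. It is smooth along their unstable manifolds, and it is transversally smooth on every basic set. Nothing is assumed about the periods or the regularity of the stable foliation.
\end{abstract}

\section{Introduction}

The theory of uniform hyperbolicity decomposes the recurrent dynamics into finitely many pieces and shows that each piece is stable. For star vector fields, the first half of this program is now available on a $C^1$-open and dense set. These vector fields are multi-singular hyperbolic, in the sense of Bonatti--da Luz~\cite{BdL} and Crovisier--da Luz--Yang--Zhang~\cite{CLYZ}, and they have finitely many chain recurrence classes, by a recent result of Li--Pacifico--Yang--Yang--Zheng~\cite{LPYYZ}.

This text is about the second half: what does the topological dynamics of such a piece remember of the vector field? For a hyperbolic attractor the multipliers of periodic orbits can be deformed freely. The geometric Lorenz attractor is not structurally stable, but Guckenheimer and Williams~\cite{GW} proved that two parameters describe all the nearby topological types. We prove that in higher center-unstable dimension, as in the examples of Bonatti--Pumari\~no--Viana~\cite{BPV}, the topological type generically determines every multiplier.

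\medskip
We denote by $\cX^r(M)$ the space of $C^r$ vector fields on a closed manifold $M$, and by $(\varphi_t)$ the flow of a vector field $X$. The \emph{multipliers} of a periodic orbit are the complex eigenvalues of the derivative of its return map. An \emph{orbit equivalence} between attractors $\Lambda$ and $\Lambda'$ is a homeomorphism $h$ between neighborhoods of these sets which sends $\Lambda$ to $\Lambda'$ and oriented orbits to oriented orbits. Composing with the projection along the flow, it induces a local homeomorphism between any cross-sections at a regular point $z$ and at $h(z)$. We still denote it by $h$.

\paragraph{a-- Multidimensional Lorenz attractors.}
\begin{Definition}\label{d.attractor}
For an open set $U\subset M$, let $\cA(U)$ be the $C^1$-interior of the set of vector fields for which $U$ is a trapping region whose maximal invariant set $\Lambda$ satisfies:
\begin{enumerate}[i.]
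\item $\Lambda$ is singular hyperbolic: there is a dominated splitting $TM|_\Lambda=E^{ss}\oplus E^{cu}$, the bundle $E^{ss}$ is uniformly contracted, and the area of the $2$-planes of $E^{cu}$ is uniformly expanded;
\item $\Lambda$ contains a singularity, its singularities are hyperbolic, and $\dim E^{cu}\geq 3$;
\item the periodic orbits of $\Lambda$ are dense in $\Lambda$ and pairwise homoclinically related.
\end{enumerate}
\end{Definition}

The third item and the robustness are mild requirements. By Crovisier--Yang~\cite{CY}, on an open and dense subset of $\cX^1(M)$ they hold for every Lyapunov stable chain recurrence class satisfying the first two items. By Shi--Gan--Wen~\cite{SGW}, the Lyapunov stable classes of a $C^1$-generic star vector field are therefore of three types: hyperbolic, singular hyperbolic with $\dim E^{cu}=2$, or as in Definition~\ref{d.attractor}.

\paragraph{b-- Rigidity.} Our results apply to the third type, on any manifold.

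\begin{theoremalph}\label{t.A}
There exist a $C^1$-open and dense subset $\cO(U)$ of $\cA(U)$ and a $C^\infty$-residual subset $\cR(U)$ of $\cO(U)\cap\cX^\infty(M)$ with the following property. Let $X\in\cR(U)$ and $X'\in\cR(U')$, possibly on different manifolds, and let $h$ be an orbit equivalence between their attractors $\Lambda,\Lambda'$. Then for every periodic orbit $\gamma\subset\Lambda$:
\begin{enumerate}
\item $\gamma$ and $h(\gamma)$ have the same multipliers;
\item in smooth coordinates which linearize the return maps, $h$ is linear on the local unstable manifold. In particular it is $C^\infty$ along $W^u(\gamma)$, transversally to the flow.
\end{enumerate}
\end{theoremalph}

The equivalence is also smooth across the unstable manifolds. A \emph{basic set} is a locally maximal transitive hyperbolic set without singularities.

\begin{theoremalph}\label{t.B}
In the setting of Theorem~\ref{t.A}, let $K\subset \Lambda$ be a basic set and let $N,N'$ be cross-sections at $z\in K$ and at $h(z)$. Then, near $z$, the map $h$ coincides on $K\cap N$ with a local $C^\infty$ diffeomorphism from $N$ to $N'$.
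\end{theoremalph}

The vector fields need not be close to each other. The set $\cR(U)$ is defined by explicit conditions in Section~\ref{s.generic}. The proofs use the genericity of both vector fields and the fact that $\Lambda$ is an attractor, so the following questions are left open.

\begin{Question}
Does Theorem~\ref{t.A} hold for an arbitrary smooth $X'$? Does it extend to the multi-singular hyperbolic classes of saddle type which contain a singularity?
\end{Question}

\paragraph{c-- Earlier work and method.}
Since Palis~\cite{P}, topological invariants built from eigenvalues have been obtained from non-transverse connections between periodic orbits. In our attractors all such connections are transverse, robustly. In hyperbolic dynamics, the smoothness of a conjugacy is deduced from an assumed coincidence of periodic data, see de la Llave~\cite{dlL}. Theorem~\ref{t.A} is closer in spirit to the topological rigidity of generic holomorphic foliations~\cite{I,N}.

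The source of the rigidity is the unstable manifold of a singularity. It has codimension one in the center-unstable direction, and both it and its image under $h$ are smooth. Generically it approximates the strong unstable leaves of a periodic orbit so well that the images of these leaves are algebraic. The obstruction to singular domination found in~\cite{CLYZ} then forces the images to be strong unstable leaves.

From there we adapt known ideas. Maps close to the identity give the regularity of $h$ in one direction, as in Nakai~\cite{N}. This provides a matching function in the sense of Gogolev--Rodriguez Hertz~\cite{GRH}. The multipliers are read from its asymptotic expansion along heteroclinic orbits, as is done for lengths in~\cite{BDKL}.

\section{Preliminaries}\label{s.prelim}

\paragraph{a-- The attractor.}
Let $X\in\cA(U)$ and write $\dim E^{ss}=\ell$ and $\dim E^{cu}=k+1$, so that $k\geq2$. By~\cite[Theorem C]{CLYZ} and its proof, $X$ is tangent to $E^{cu}$ on $\Lambda$, and the linear Poincar\'e flow has a dominated splitting $\cN^s\oplus\cN^u$ with dimensions $\ell$ and $k$. Each singularity has stable dimension $\ell+1$ and unstable dimension $k$. Compact invariant subsets without singularities are hyperbolic.

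The unstable manifolds of the periodic orbits and of the singularities are contained in $\Lambda$, and their tangent spaces are contained in $E^{cu}$. Hence heteroclinic orbits between periodic orbits are transverse. For any periodic orbit $\gamma$, the set $W^s(\gamma)\cap\Lambda$ is dense in $\Lambda$, and $W^s(\gamma)$ contains the strong stable manifolds of these points. Consequently, a $k$-disc through a regular point $z\in\Lambda$ which is transverse to $E^{ss}\oplus\RR X$ meets $W^s(\gamma)$ arbitrarily close to $z$.

\paragraph{b-- Linear charts.}
Assume that $X$ is smooth. A periodic orbit $\gamma$ is \emph{non-resonant} if its $k+\ell$ multipliers are multiplicatively independent. We order them as
$$|\mu_\ell|\leq\dots\leq|\mu_1|<1<|\lambda_1|\leq\dots\leq|\lambda_k|.$$
They are simple, and only complex conjugate multipliers have equal moduli. By Sternberg's theorem~\cite{St}, a cross-section has a $C^\infty$ chart in which the return map is linear:
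$$f(x,y)=(Lx,Sy),\qquad (x,y)\in\RR^k\times\RR^\ell.$$
We use eigencoordinates $x_i,y_j$, which are complex for non-real multipliers. We work in a small open polydisc $B=B^u\times B^s$, and identify $B^u,B^s$ with subsets of the axes.

The local weak stable manifold of $x\in B^u$ cuts the section along a graph $\{(s(x,y),y)\}$, the \emph{stable leaf} of $x$. Here $s(x,0)=x$, the map $s(x,\cdot)$ is $C^\infty$, and it depends continuously on $x$ in the $C^1$-topology. When $\lambda_1$ is real, the sets
$$F_t=\{x\in B^u:x_1=t\}$$
are the plaques of the codimension-one strong unstable foliation of $B^u$.

\paragraph{c-- Transitions.}
Consider a heteroclinic orbit from $\gamma_0$ to $\gamma$; the case $\gamma_0=\gamma$ is allowed. Choose on it a point $b$ in the disc $B^u$ of $\gamma_0$ and a point $a$ in the disc $B^s$ of $\gamma$. Let $T$ be the Poincar\'e map from a neighborhood of $b$ to a neighborhood of $a$. The image $W$ of $\{y=0\}$ is a graph. We define smooth germs $w,\xi$ at $0\in\RR^k$ and an invertible matrix $J$ by
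$$T(\xi(x),0)=(x,w(x)),\qquad J=D\xi(0).$$
Thus $\xi(0)=b$ and $w(0)=a$. For $x$ in the disc $B^u$ of $\gamma$ and $n$ large, a unique point $(\zeta_n,w(\zeta_n))$ of $W$ is sent by $f^n$ to the stable leaf of $x$. The point $\zeta_n=\zeta_n(x)$ solves
\begin{equation}\label{e.zeta}
\zeta_n=L^{-n}s\big(x,S^nw(\zeta_n)\big).
\end{equation}

Let $h$ be an orbit equivalence with another such attractor, whose corresponding objects are denoted with a prime. The dimensions $k,\ell$ are the same. After shrinking the polydiscs of $X$, the map $h$ conjugates $f$ to $f'$ and $T$ to $T'$. It sends stable leaves into stable leaves: this is clear for the leaves contained in $W^s(\gamma)$, and these are dense. Hence
\begin{equation}\label{e.match}
h\big(\xi(\zeta_n(x))\big)=\xi'\big(\zeta'_n(h(x))\big).
\end{equation}

\paragraph{d-- Exponential expansions.}
A sequence $(u_n)$ has the \emph{expansion} $\sum_z c_zz^n$ if, for each $\rho>0$, only finitely many terms have $|z|\geq\rho$ and $u_n-\sum_{|z|\geq\rho}c_zz^n=o(\rho^n)$. We write $u_n\approx v_n$ if $u_n-v_n=o(\rho^n)$ for every $\rho>0$.

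\begin{Lemma}\label{l.expansion}
\begin{enumerate}
\item A sequence has at most one expansion.
\item Let $A$ be a linear contraction with multiplicatively independent eigenvalues, and let $v_n\to v$, where all the eigencoordinates of $v$ are non-zero. If a smooth function satisfies $G(A^nv_n)\approx0$, then its Taylor series at $0$ vanishes.
\end{enumerate}
\end{Lemma}
\begin{proof}
A finite sum $\sum_{|z|=1}c_zz^n$ has mean square $\sum|c_z|^2$, so it tends to $0$ only if all its coefficients vanish. This gives the first item. If the Taylor series of $G$ does not vanish, consider its non-zero monomials whose eigenvalue under $A$ has the largest modulus $\rho$. These eigenvalues are distinct. Then $\rho^{-n}G(A^nv_n)$ is, up to $o(1)$, a non-trivial sum of the form above.
\end{proof}

\section{Generic attractors}\label{s.generic}

\subsection{The open set $\cO(U)$}
Let $\cO(U)$ be the set of $X\in\cA(U)$ such that:
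\begin{itemize}
\item[(O1)] some periodic orbit of $\Lambda$ satisfies $1<\lambda_1<|\lambda_2|$;
\item[(O2)] for each $1\leq i<k$, some periodic orbit of $\Lambda$ has non-real conjugate multipliers $\lambda_i,\lambda_{i+1}$, and no other multiplier with that modulus.
\end{itemize}

\begin{Proposition}
$\cO(U)$ is $C^1$-open and dense in $\cA(U)$.
\end{Proposition}
\begin{proof}
The openness is clear. We use two results on continuous linear cocycles over the periodic points of a horseshoe. First, an arbitrarily small perturbation has a periodic point with simple positive eigenvalues~\cite[Lemmas 1.9 and 4.16]{BDP}. Second, either some $\e$-perturbation has eigenvalues as in (O2), or the cocycle has a dominated splitting of index $i$, with constants depending only on $\e$, the dimension and a bound for the cocycle~\cite[Proposition 2.4]{BDP}.

Every periodic orbit of $\Lambda$ belongs to a suspended horseshoe. This has a cross-section with return times in $[\tau,3\tau]$, where $\tau>0$ is small and independent of the horseshoe. We apply the two results to the linear Poincar\'e flow on $\cN^u$, which is uniformly bounded for such times. The perturbations are realized by Franks' lemma for flows~\cite[Theorem A.1]{BGV}. This gives the density of (O1).

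Suppose that (O2) fails on an open set for some $i$. On a smaller open set, the periodic orbits have a uniform dominated splitting of index $\ell+i$ for the linear Poincar\'e flow. By density it extends to all the regular points of $\Lambda$. Each singularity $\sigma\in\Lambda$ is hyperbolic and accumulated by periodic orbits, so both its invariant manifolds meet $\Lambda\setminus\{\sigma\}$. In this situation, \cite[Proposition 3.7]{CLYZ} states that a robust domination is a singular domination. This means that $\sigma$ has either a strong stable manifold of dimension $\ell+i$, or a strong unstable manifold of dimension $k-i$, which meets $\Lambda$ only at $\sigma$. The first would be all of $W^s(\sigma)$, and the second is contained in $\Lambda$. Both cases are impossible.
\end{proof}

\subsection{Orbits which avoid the singularities}
Since $k\geq2$, the unstable manifold of a singularity contains arcs transverse to the flow. We show that they contain points which never return near the singularities. This will allow $C^\infty$ perturbations.

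Fix $X\in\cA(U)$ and a small neighborhood $V_0$ of the singularities of $\Lambda$. For $z\in\Lambda\setminus V_0$, a \emph{$\delta$-disc at $z$} is a $C^1$ graph through $z$, in the normal section at $z$, over the $\delta$-ball of $\cN^u(z)$. Its slope is required to be less than a small fixed constant.

\begin{Lemma}\label{l.avoid}
Let $\gamma\subset\Lambda$ be a periodic orbit. For every small $\delta>0$ there is a neighborhood $V$ of the singularities of $\Lambda$ such that the following holds for all the vector fields in a $C^1$-neighborhood of $X$.

Let $\Delta$ be a $\delta$-disc and let $\Gamma\subset\Delta\cap\Lambda$ be a continuum joining its center to its boundary. Then some point of $\Gamma$ has a forward orbit which avoids $V$, and is a limit of points of $\Delta\cap W^s(\gamma)$ whose forward orbits avoid $V$.
\end{Lemma}
\begin{proof}
Near each singularity choose coordinates $(u,v)$ in which the local stable manifold is $\{u=0\}$ and $|u|$ increases along the other orbits. Fix an exit section $\{|u|=r\}$. As $V_0$ is small, there is a neighborhood $V_1$ of $\overline{V_0}$, disjoint from the exit sections, such that each point of $V_1$ either lies in a local stable manifold or reaches an exit section.

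The sectional expansion holds in an invariant cone field around $E^{cu}$, on a neighborhood of $\Lambda$. Consider a Poincar\'e map from a $\delta$-disc to a normal section outside $V_0$, or to an exit section, with transition times at least $\tau-1$. It expands by at least $ce^{\eta\tau}$, for constants $c,\eta>0$, and its image is almost tangent to $\cN^u$. Fix $\tau$ large. If $\delta$ is then small enough, any $\delta$-disc $\Delta$ satisfies:
\begin{itemize}
\item $\varphi_\tau(\Delta)$ is contained in $V_1$ or is uniformly far from $V_0$;
\item at most one point of $\Delta$ is sent by $\varphi_\tau$ to a local stable manifold of a singularity.
\end{itemize}
For the second item, note that the preimages of these local manifolds are compact submanifolds. Areas along them are eventually contracted, so they are uniformly transverse to the $\delta$-discs.

The continuum $\Gamma$ contains points at radii $0$ and $3\delta/4$. Around one of them, say $z_1$, the subdisc $\Delta'$ of radius $\delta/8$ lies at distance at least $\delta/8$ from $\partial\Delta$ and from the exceptional point. By transversality, $\varphi_\tau(\Delta')$ is uniformly far from the local stable manifolds. If it is contained in $V_1$, we follow it to the exit section. Otherwise we project it to the normal section at $\varphi_\tau(z_1)$. In both cases we get a Poincar\'e map, defined on all of $\Delta'$, whose orbit segments avoid a fixed neighborhood $V$ of the singularities.

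By the expansion, the image of $\Delta'$ contains, after projection to the normal section, a $\delta$-disc at the image of $z_1$. Let $\Delta_1\subset\Delta'$ be its preimage. The component of $z_1$ in $\Gamma\cap\Delta_1$ reaches $\partial\Delta_1$, so the construction can be repeated.

We get nested discs $\Delta_n$ which shrink to a point of $\Gamma$. Each is mapped onto a $\delta$-disc along orbits avoiding $V$. By Section~\ref{s.prelim}.a and compactness, a fixed compact part of $W^s(\gamma)$ meets every $\delta$-disc. It remains to reduce $V$ so that it avoids the forward orbit of this compact set. All the choices persist under $C^1$-small perturbations.
\end{proof}

\subsection{The residual set $\cR(U)$}
Let $\cR(U)$ be the set of smooth $X\in\cO(U)$ satisfying the four conditions below. They are not affected by shrinking the polydiscs or rescaling the eigencoordinates. We write $s_1$ for the first coordinate of $s$.

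\begin{itemize}
\item[(G1)] The periodic orbits of $\Lambda$ are non-resonant.

\item[(G2)] For every heteroclinic or homoclinic orbit between periodic orbits, the following numbers are non-zero: the eigencoordinates of $a$ and $b$, the minors of $J$ of all orders in eigencoordinates, and the derivatives $\partial_{y_j}s_1(b,0)$ and $\partial^2_{y_j}s_1(b,0)$ for $1\leq j\leq\ell$.

\item[(G3)] There exist an orbit $p$ as in (O1), a singularity $\sigma\in\Lambda$, a compact $(k-1)$-disc $D\subset W^u(\sigma)$ transverse to $X$, and a neighborhood $V$ of the singularities with the following property. For each plaque $F_t$ of $p$ there are sets $D_j\subset D$ and positive integers $N_j,n_j$ such that:
\begin{itemize}
\item $n_j/N_j\to\infty$ and $\diam D_j\leq\lambda_1^{-n_j}$;
\item a Poincar\'e map $\pi_j$ sends $D_j$ into $B$ in time at most $N_j$, along orbits avoiding $V$;
\item $\pi_j(D_j)$ stays in $B$ during $n_j$ iterates of $f$, and each point of $F_t$ is a limit of points of $f^{n_j}\pi_j(D_j)$.
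\end{itemize}

\item[(G4)] For every periodic orbit with real $\lambda_1$ and each of its homoclinic orbits, any non-empty open subset of $B^u$ contains two points of a common plaque $F_t$ at which the function $x\mapsto\operatorname{Re}\big(a_1\partial_{y_1}s_1(x,0)\big)$ takes different values.
\end{itemize}

\begin{Proposition}
$\cR(U)$ is residual in $\cO(U)\cap\cX^\infty(M)$.
\end{Proposition}
\begin{proof}
Periodic orbits and transverse connections have continuations, and the space is second countable. We may therefore treat one such orbit at a time, locally in $X$. Condition (G1) excludes countably many non-trivial relations between multipliers, so it is residual.

Near a vector field satisfying (G1), and for any finite $r$, there are $C^r$ linearizing charts which depend continuously on the vector field~\cite{Se}. For $r$ large, their $2$-jets along the axes are unique up to rescaling the eigencoordinates. Indeed, a $C^r$ map commuting with $f$ has a linear Taylor polynomial at $0$, and its $2$-jet along each axis is determined by iterating towards $0$. Thus the quantities in (G2) and (G4), and the plaques $F_t$, vary continuously. Each of (G2)--(G4) follows from countably many open conditions; for (G3) one uses a countable dense set of plaques and a sequence of precisions. We check the density of these conditions, starting from a vector field satisfying (G1).

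\smallskip
\emph{Condition (G2).} A perturbation in a small flow box on the connection composes $T$ with any local diffeomorphism close to the identity. Each condition is the non-vanishing of a non-zero rational function of the $2$-jet of the transition.

\smallskip
\emph{Condition (G3).} Fix $p$, $\sigma$ and $D$. A small arc of $D$ lies in a $\delta$-disc, so Lemma~\ref{l.avoid} gives a neighborhood $V$ which is valid for all nearby vector fields. For each of them, some $z\in D$ is a limit of points $z_*\in W^s(p)$ whose forward orbits avoid $V$.

We perturb in a flow box contained in $V$, on the backward orbit of $z$. This replaces $D$ near $z$ by any $C^\infty$-close disc, and does not change the flow near the forward orbits of the points $z_*$. So we may assume that $D$ contains such a point. Let $\pi$ be a Poincar\'e map sending it into $B^s$. We may also assume that the $x$-projection of $\pi(D)$ is transverse to the $x_1$-axis at $0$.

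Keeping $\pi$ fixed, we make a further perturbation, which tends to $0$ as $n\to\infty$. It turns this projection into a graph
$$x_1=\lambda_1^{-n}t+g_n(x_2,\dots,x_k),$$
where $g_n(0)=0$ and the $g_n$ are uniformly Lipschitz. Since $\lambda_1<|\lambda_2|$, the image under $f^n$ of a piece of diameter $O(|\lambda_2|^{-n})$ converges to $F_t$. The integer $n$ is arbitrarily large compared to the transition time of $\pi$, as required.

\smallskip
\emph{Condition (G4).} Let $\gamma$ be the periodic orbit and let $O\subset B^u$ be a ball. We may assume $a_1\neq0$. By Lemma~\ref{l.avoid}, there is $V$ such that each plaque passing near the center of $O$ contains a point of $O$ whose forward orbit avoids $V$. We take $V$ disjoint from the given homoclinic orbit and from the orbit segments defining $f$ on $B$.

Points with dense forward orbit are dense in $\Lambda$. Following their stable manifolds, we find near the center of $O$ an open set of points whose forward orbits enter $V$. It contains a point $b_*\in W^s(\gamma)$. Let $x\in O$ be a point of the same plaque whose forward orbit avoids $V$. A perturbation supported in $V$, which preserves the orbit of $b_*$, tilts the stable leaf of $b_*$ in any prescribed direction. It does not change the tangent space to the leaf of $x$. The two values can thus be made different.
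\end{proof}

\section{Rigidity of the multipliers: proof of Theorem~\ref{t.A}}

We fix $X,X',h$ as in Theorem~\ref{t.A}. Let $p$ be the orbit given by (G3) for $X$, and let $p'=h(p)$. At this stage we do not know that $\lambda'_1$ is real.

\subsection{The images of the plaques are algebraic}

\begin{Lemma}\label{l.algebraic}
Let $r$ satisfy $|\lambda_1'|^{r+1}>|\lambda'_k|$. Each set $h(F_t)$ is contained in the zero set of a non-zero real polynomial of degree at most $r$.
\end{Lemma}
\begin{proof}
Take $D_j,N_j,n_j$ from (G3). The letter $C$ denotes constants independent of $j$. Since $e^{CN_j}\diam D_j\to0$, the orbits of $D_j$ remain $o(1)$-close to each other until they reach $B$. So do their images under $h$. By compactness, these images avoid a fixed neighborhood of the singularities and have time length at most $CN_j$.

Hence $h\pi_j(D_j)=\pi'_j(D'_j)$, where $D'_j$ is a set of diameter $o(1)$ in a fixed sphere $D'\subset W^u(h(\sigma))$ transverse to $X'$. The map $\pi'_j$ is a composition of $O(N_j)$ Poincar\'e maps which, together with their inverses, are uniformly bounded in $C^{r+1}$.

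The chords of $D'_j$ are almost tangent to the unstable normal bundle, and by domination they remain so at each step. Thus the chords of $\pi'_j(D'_j)$ are comparable to their $x$-projections. These have length $O(|\lambda'_1|^{-n_j})$, because the set stays in $B'$ for $n_j$ iterates. It follows that
$$\diam D'_j\leq e^{CN_j}|\lambda'_1|^{-n_j}.$$

Choose a point of $D'_j$ and let $z_j\in\RR^k$ be its image under $x\circ\pi'_j$. On a ball of radius $e^{-CN_j}$ in $D'$ around this point, $x\circ\pi'_j$ has conorm at least $e^{-CN_j}$ and $C^{r+1}$-norm at most $e^{CN_j}$. By the inverse function theorem, the image of a ball of this kind is a graph over its tangent hyperplane at $z_j$. As $n_j/N_j\to\infty$, the ball contains $D'_j$. So $x\circ\pi'_j(D'_j)$ lies in the zero set of a function $G_j$, defined on a ball of radius $e^{-CN_j}$ around $z_j$, with
$$\|DG_j(z_j)\|=1,\qquad \|G_j\|_{C^{r+1}}\leq e^{CN_j}.$$

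Let $R_j(x)$ be the Taylor polynomial of degree $r$ of $G_j$ at $z_j$, evaluated at $(L')^{-n_j}x$. Its derivative at the point $(L')^{n_j}z_j$, which stays bounded, has norm at least $C^{-1}|\lambda'_k|^{-n_j}$. The norm of $R_j$ in the space of polynomials therefore has a lower bound of the same form. On the $x$-projection of $hf^{n_j}\pi_j(D_j)$, Taylor's formula gives
$$|R_j|\leq e^{CN_j}|\lambda'_1|^{-(r+1)n_j}=o(\|R_j\|).$$
Any limit of $R_j/\|R_j\|$ vanishes on $h(F_t)$.
\end{proof}

\begin{Lemma}\label{l.regular}
There is a non-empty open set $O\subset h(B^u)$ in which the sets $h(F_t)$ are $C^1$ hypersurfaces, tangent to the kernel of a continuous non-vanishing $1$-form $\nu$.
\end{Lemma}
\begin{proof}
Let $m$ be the least integer for which there is an open box $I\times Z\subset B^u$ such that each $h(\{t\}\times Z)$, $t\in I$, is annihilated by a non-zero polynomial $R_t$ of degree at most $m$. For any ball $Z_0\subset Z$, the set of $t$ such that $h(\{t\}\times Z_0)$ is annihilated in a smaller degree is closed and has empty interior. By Baire's theorem there is $t_0\in I$ such that no open piece of $H=h(\{t_0\}\times Z)$ is annihilated in a degree less than $m$.

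The polynomial $R_{t_0}$ is irreducible, since otherwise one of its factors would vanish on an open piece of $H$. It is unique up to a scalar, since the common zeros of two coprime polynomials have dimension at most $k-2$. After normalization we thus have $R_t\to R_{t_0}$ as $t\to t_0$. Moreover $DR_{t_0}$ does not vanish identically on $H$, because it has smaller degree.

Take a small cylinder around a point of $H$ where $DR_{t_0}\neq0$. For $t$ near $t_0$, the zero set of $R_t$ in this cylinder is a graph with uniformly bounded $C^2$-norm. By invariance of domain, the trace of $h(F_t)$ is open and closed in the graph, hence equal to it. These graphs vary continuously with $t$ in the $C^0$-topology, and so also in the $C^1$-topology.
\end{proof}

\subsection{The strong unstable foliation is preserved}
For a periodic orbit $q$ with $|\lambda_i|<|\lambda_{i+1}|$, or for $i=k$, let $E_i(q)\subset\RR^k$ be the real invariant space associated to $\lambda_1,\dots,\lambda_i$. The smallest such space has dimension one or two; we call it the \emph{weak space}.

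\begin{Lemma}\label{l.transverse}
There is a homoclinic orbit of $p'$, with initial point $b'\in O$ and matrix $J'$, such that $\nu(b')\circ J'$ does not vanish on the weak space of $p'$.
\end{Lemma}
\begin{proof}
Only $X'$ is involved, and we omit the primes on its transitions. For $b\in O\cap W^s(q)$, let $J_b$ be the matrix of the corresponding connection from $p'$ to $q$. Say that $(q,i)$ is \emph{annihilated} if $\nu(b)\circ J_b$ vanishes on $E_i(q)$ for all such $b$.

If the lemma fails, there is an annihilated pair $(q,i)$. Choose one with $i$ maximal. Then $i<k$, because $\nu\neq0$. Let $\tilde q$ be the orbit given by (O2) for $i$, with unstable linear part $\tilde L$. Fix a connection from $\tilde q$ to $q$, with matrix $J_*$.

Take any $b\in O\cap W^s(\tilde q)$. By the inclination lemma, there are points $b_n\to b$ of $O\cap W^s(q)$ whose orbits turn $n$ times around $\tilde q$ and then follow the fixed connection. Their matrices are
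$$J_{b_n}=(J_b+o(1))\,\tilde L^{-n}\,(J_*+o(1)).$$
By (G2), no Pl\"ucker coordinate of $J_*E_i(q)$ vanishes. Under $\tilde L^{-n}$, the dominant ones have indices $\{1,\dots,i-1,i\}$ and $\{1,\dots,i-1,i+1\}$. The rotation on the plane of the multipliers $\lambda_i,\lambda_{i+1}$ of $\tilde q$ is irrational by (G1). So the spaces $\tilde L^{-n}(J_*+o(1))E_i(q)$ accumulate on the sum of $E_{i-1}(\tilde q)$ with any line of that plane (here $E_0=0$).

These limit spaces span $E_{i+1}(\tilde q)$. By continuity of $\nu$, the form $\nu(b)\circ J_b$ vanishes on them. Thus $(\tilde q,i+1)$ is annihilated, which is a contradiction.
\end{proof}

\begin{Proposition}\label{p.foliation}
The multiplier $\lambda'_1$ of $p'$ is real and positive, and there is a local homeomorphism $\phi$ of $\RR$ such that $h(x)_1=\phi(x_1)$ on the disc $B^u$ of $p$.
\end{Proposition}
\begin{proof}
Use the homoclinic orbit of Lemma~\ref{l.transverse} and the corresponding orbit of $X$. Transport the foliation $\{F_t\}$ to $f^n(W)$ by $f^nT$, and the foliation $\{h(F_t)\}$ to $(f')^n(W')$ by $(f')^nT'$. The map $h$ sends the first one to the second.

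In the coordinate $x$, the first foliation is given by the level sets of $\xi_1(L^{-n}x)$. Since $J_{11}\neq0$, it converges to $\{F_t\}$. The second is tangent to the kernel of
$$\tilde\nu\big((L')^{-n}x\big)\circ(L')^{-n},\qquad\text{where }\tilde\nu=(\xi')^*\nu.$$
After multiplication by $|\lambda'_1|^n$, and along a subsequence, these forms converge uniformly on bounded sets to a constant form $\omega$. It involves only the weak coordinates, and it is non-zero by Lemma~\ref{l.transverse}. So on any fixed ball the leaves are graphs over $\ker\omega$ whose slopes tend to $0$.

Passing to the limit, $\omega$ is constant on each $h(F_t)$. As $h(F_0)$ is invariant under $(L')^{-1}$, the real form $\omega$ is an eigenform of $L'$. Hence the weak space is a line, and $\omega$ is a multiple of the first coordinate. This defines a continuous map $\phi$. It is open because $h$ is open, hence it is strictly monotone. The relation $\phi(\lambda_1t)=\lambda'_1\phi(t)$ gives $\lambda'_1>0$.
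\end{proof}

\subsection{The weak coordinate is preserved}

\begin{Proposition}\label{p.linear}
The map $\phi$ is linear.
\end{Proposition}
\begin{proof}
Fix a homoclinic orbit of $p$ and put $u_n(x)=\xi_1(\zeta_n(x))$. By~\eqref{e.match},
\begin{equation}\label{e.u}
u'_n(h(x))=\phi(u_n(x)).
\end{equation}
Since $J_{11}\neq0$, we can write $\xi_1(x)=g(x_1+\rho(x))$, where $g(t)=\xi_1(t,0,\dots,0)$ and $\rho$ vanishes on the $x_1$-axis. The function $v_n=\lambda_1^n\,g^{-1}\circ u_n$ has the same level sets as $u_n$. By~\eqref{e.zeta}, uniformly in $x$,
\begin{align*}
v_n(x)&=s_1\big(x,S^nw(\zeta_n)\big)+\lambda_1^n\rho(\zeta_n)\\
&=x_1+\partial_ys_1(x,0)S^na+\lambda_1^nD\rho(0)L^{-n}x+o(\theta^n),
\end{align*}
where $\theta=\max(|\mu_1|,|\lambda_1/\lambda_2|)$. These two rates are different by (G1). The same formulas hold for $X'$.

We let $n\to\infty$ along a sequence for which the arguments of the $n$-th powers of $\mu_1,\lambda_2,\mu'_1,\lambda'_2$ all tend to $0$. Then
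\begin{equation}\label{e.v}
v_n(x)=x_1+\theta^n\big(e(x)+o(1)\big),\qquad
v'_n(x)=x_1+(\theta')^n\big(e'(x)+o(1)\big).
\end{equation}
According to which rate dominates, the continuous function $e$ is a non-zero multiple of the function in (G4), or of $\operatorname{Re}(J_{12}x_2)$. In both cases the condition $e(x)\neq e(\tilde x)$ is open and dense among the pairs $(x,\tilde x)$ lying in a common plaque. The same holds for $e'$. By Proposition~\ref{p.foliation}, we can choose a pair in a plaque $F_{t_0}$ such that
$$e(x)\neq e(\tilde x)\quad\text{and}\quad e'(h(x))\neq e'(h(\tilde x)).$$

Let $x(t),\tilde x(t)$ be the points obtained by changing their first coordinate to $t$. On a small interval $I$ around $t_0$, the continuous functions
$$\beta(t)=e(x(t))-e(\tilde x(t)),\qquad\beta'(t)=e'(h(x(t)))-e'(h(\tilde x(t)))$$
are bounded away from $0$. By~\eqref{e.v} and the intermediate value theorem, for each $t\in I$ there is $\tau_n(t)$ such that $v_n(\tilde x(\tau_n(t)))=v_n(x(t))$. By~\eqref{e.u}, the images of these two points lie in a common level set of $v'_n$. Hence, uniformly on $I$,
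$$\tau_n(t)-t=\theta^n(\beta(t)+o(1)),\qquad
\phi(\tau_n(t))-\phi(t)=(\theta')^n(\beta'(t)+o(1)).$$
Iterate $\tau_n$ from one endpoint of a subinterval $[t_1,t_2]\subset I$ until it passes the other, and add the increments. This gives
$$\phi(t_2)-\phi(t_1)+o(1)=\Big(\frac{\theta'}{\theta}\Big)^n\Big(\int_{t_1}^{t_2}\frac{\beta'(t)}{\beta(t)}\,dt+o(1)\Big).$$
Both $\phi(t_2)-\phi(t_1)$ and the integral are non-zero. So $\theta=\theta'$, and $\phi$ is $C^1$ on $I$ with non-vanishing derivative.

Now choose another homoclinic orbit, whose initial point satisfies $b_1\in I$. For this orbit,
$$u_n(x)=b_1+\lambda_1^{-n}(J_{11}x_1+o(1)),\qquad
u'_n(h(x))=\phi(b_1)+(\lambda'_1)^{-n}(J'_{11}\phi(x_1)+o(1)).$$
By~\eqref{e.u} and the differentiability at $b_1$, we get $\lambda_1=\lambda'_1$ and $J'_{11}\phi(x_1)=D\phi(b_1)J_{11}x_1$.
\end{proof}

We rescale the chart of $p'$ so that $\phi$ is the identity.

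\subsection{End of the proof}\label{ss.end}
Let $\gamma$ be any periodic orbit of $\Lambda$. From now on $L,S,\lambda_i,\mu_j$ refer to $\gamma$, and we put $\alpha_i=\lambda_i^{-1}$. Fix a connection from $p$ to $\gamma$. By~\eqref{e.match}, for $x$ in the disc $B^u$ of $\gamma$,
\begin{equation}\label{e.equal}
\xi_1(\zeta_n(x))=\xi'_1(\zeta'_n(h(x))).
\end{equation}

Let $P,Q$ be small real matrices which are diagonal in the eigencoordinates, with entries $P_i,Q_j$. For fixed $x$, the implicit function theorem gives a smooth solution $\Phi(P,Q)$ of
\begin{equation}\label{e.Phi}
\Phi=P\,s(x,Qw(\Phi)).
\end{equation}
It satisfies $\Phi=P\,s(x,Qa)+O(\|P\|^2)$ and $\zeta_n(x)=\Phi(L^{-n},S^n)$.

Let $\cM$ be the multiplicative monoid generated by the $\alpha_i$ and the $\mu_j$. By (G1) it is the free commutative monoid on these generators. Taylor's formula for $\xi_1\circ\Phi$ shows that the left side of~\eqref{e.equal} has an expansion $\sum_{z\in\cM}c_zz^n$. Every $z\neq1$ which occurs in it is divisible by some $\alpha_i$, and
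\begin{equation}\label{e.coeff}
c_{\alpha_i}=J_{1i}\,x_i,\qquad
c_{\alpha_1\mu_j}=J_{11}\,\partial_{y_j}s_1(x,0)\,a_j,\qquad
c_{\alpha_1\mu_j^2}=\tfrac12J_{11}\,\partial^2_{y_j}s_1(x,0)\,a_j^2.
\end{equation}
The right side has a similar expansion over $\cM'$. By Lemma~\ref{l.expansion}, the two expansions coincide.

Take for $x$ a homoclinic point of $\gamma$. By (G2), the coefficients~\eqref{e.coeff} are non-zero for both vector fields. The non-constant terms of largest modulus show that $\alpha_1$ is $\alpha'_1$ or its conjugate. In particular it is a generator of $\cM'$. Moreover $\alpha_i$, $\alpha_1\mu_j$ and $\alpha_1\mu_j^2$ belong to $\cM'$. So $\mu_j$ is a product of integer powers of the generators of $\cM'$. Since $\alpha_1\mu_j^2\in\cM'$, each exponent $m$ satisfies $2m+1\geq0$. Thus $\mu_j\in\cM'$, and $\cM\subset\cM'$.

By symmetry $\cM=\cM'$, so the two monoids have the same generators. Each $\alpha_i$ is divisible by one of the $\alpha'_{i'}$, hence equal to it. Therefore $L,L'$ have the same eigenvalues, and so have $S,S'$. This proves the first item.

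Index the multipliers of both orbits in the same way. For any $x\in B^u$, the coefficients of $\alpha_i^n$ give $J'_{1i}\,h(x)_i=J_{1i}\,x_i$. Hence $h$ is linear on $B^u$, and Theorem~\ref{t.A} is proved. \qed

\section{Smoothness on basic sets: proof of Theorem~\ref{t.B}}

We fix a periodic orbit $\gamma\subset K$. By Section~\ref{ss.end}, the chart of $h(\gamma)$ can be chosen so that $f'=f$ and $h$ is the identity on $B^u$.

\subsection{The transitions have the same Taylor series}

\begin{Proposition}\label{p.formal}
After rescaling the stable coordinates of $h(\gamma)$, the map $h$ fixes all the homoclinic points of $\gamma$ in $B^s$. For each homoclinic orbit, $T$ and $T'$ then have the same Taylor series at $b$.
\end{Proposition}
\begin{proof}
For a homoclinic orbit of $\gamma$, equation~\eqref{e.match} now reads $\xi(\zeta_n(x))=\xi'(\zeta'_n(x))$. By uniqueness of expansions, $\xi\circ\Phi=\xi'\circ\Phi'$ as formal series in $(P,Q)$. Take for $x$ a homoclinic point, chosen once and for all. Setting $Q=0$ gives $\xi(Px)=\xi'(Px)$. Hence $\xi=\xi'$, and then $\Phi=\Phi'$, as formal series. In the first coordinate of~\eqref{e.Phi}, the terms which are linear in $Q_j$ give
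$$\partial_{y_j}s_1(x,0)\,w_j(Px)=\partial_{y_j}s'_1(x,0)\,w'_j(Px).$$
The two derivatives are non-zero and do not depend on the homoclinic orbit. After a rescaling of the stable coordinates, we get $w=w'$ formally for every homoclinic orbit. In particular $h(a)=a$. Moreover $h|_W$, which is smooth, is infinitely tangent to the inclusion at $a$. As $h$ commutes with $f$, this implies
\begin{equation}\label{e.flat}
h(z_n)\approx z_n\quad\text{for any sequence }z_n\in f^n(W)\cap B.
\end{equation}

Let $\Sigma$ be the stable leaf of $b$. Since $h$ fixes the homoclinic points of $B^s$, it coincides with $(T')^{-1}T$ at the homoclinic points of $\Sigma$ near $b$. The points of $\Sigma\cap f^n(W)$ are among them, and have $y$-coordinates $S^n(a+o(1))$. By~\eqref{e.flat} and Lemma~\ref{l.expansion}, the map $(T')^{-1}T|_\Sigma$ is infinitely tangent to the inclusion at $b$.

By the inclination lemma, there are points $z_n\in f^n(W)$ converging to $b$ such that $f^nT(z_n)\in\Sigma$. The points $f^nT(z_n)$ are homoclinic and converge exponentially to $b$. Hence $hf^nT(z_n)\approx f^nT(z_n)$, and applying $f^{-n}$ gives $hT(z_n)\approx T(z_n)$. With~\eqref{e.flat} we obtain
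$$T'(z_n)\approx T'h(z_n)=hT(z_n)\approx T(z_n).$$
By transversality, $(x\circ T,y)$ is a chart centered at $b$. In this chart, $z_n=(L^{-n}(b+o(1)),S^n(a+o(1)))$. Lemma~\ref{l.expansion} shows that $T-T'$ is flat at $b$.
\end{proof}

\subsection{Uniform bounds}
A \emph{transverse jet} at a regular point $z$ is the infinite jet of a map from a cross-section at $z$ to a cross-section at $h(z)$, sending $z$ to $h(z)$. The Poincar\'e maps of $X$ and $X'$ transport these jets along orbits.

In the charts of $\gamma$ and $h(\gamma)$, consider the jet of the identity at each point of $B^u$. Since $f=f'$, its transport defines a smooth invariant field of transverse jets $\Theta$ on $W^u(\gamma)$. By Proposition~\ref{p.formal}, $\Theta$ is also the jet of the identity at the homoclinic points of $B^s$. Consequently:
\begin{itemize}
\item[$(*)$] each component of $\Theta$ is bounded on the homoclinic points which lie in a given compact part of $W^s(\gamma)$.
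\end{itemize}
Let $K_0=K\cap W^s(\gamma)\cap W^u(\gamma)$. This set is dense in $K$ and stable under the local product.

\begin{Lemma}\label{l.bounds}
Each component of $\Theta$ is bounded on $K_0$.
\end{Lemma}
\begin{proof}
On the normal sections at the points of $K$ and $h(K)$, choose uniformly smooth coordinates $(u,v)$ in which the local unstable disc is $\{v=0\}$. Fix $\tau$ such that the Poincar\'e map $G_z$ from $z$ to $z^-=\varphi_{-\tau}(z)$ contracts this disc by a factor at most $1/2$. Let $H_z$ be the corresponding Poincar\'e map from $h(z^-)$ to $h(z)$. On discs of a small fixed radius, these maps are uniformly smooth.

For $z\in K_0$, the field $\Theta$ along the unstable disc is a formal series $\Theta_z=\sum_m\Theta_{z,m}(u)[v]$, where $\Theta_{z,m}$ is smooth in $u$ and homogeneous of degree $m$ in $v$. The invariance reads
\begin{equation}\label{e.invariance}
\Theta_z=H_z\circ\Theta_{z^-}\circ G_z.
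\end{equation}
We prove by induction on $m$ that all the derivatives of $\Theta_{z,m}$ are bounded uniformly in $z$. Put $A(z)=\|D^r\Theta_{z,m}\|_\infty$. The point is to show that, for $r$ large,
\begin{equation}\label{e.recursion}
A(z)\leq\tfrac12A(z^-)+C.
\end{equation}
The backward orbit of $z$ converges to $\gamma$, so $A$ is bounded along it, and~\eqref{e.recursion} gives $A(z)\leq2C$. The lower derivatives are then bounded by the interpolation inequalities below.

\smallskip
\emph{The case $m=0$.} The maps $\Theta_{z,0}$ are restrictions of $h$, so they have a common modulus of continuity. Apply the Landau--Kolmogorov inequality on balls where their oscillation is small. For every $\e>0$ it gives
$$\|D^j\Theta_{z,0}\|_\infty\leq\e A(z)^{j/r}+C_\e,\qquad 1\leq j<r.$$
Differentiate~\eqref{e.invariance} $r$ times along $\{v=0\}$. The term which contains $D^r\Theta_{z^-,0}$ is at most $2^{-r}\|DH_z\|A(z^-)$. This is at most $A(z^-)/4$ for $r$ large. The other terms are bounded multiples of products of derivatives of orders less than $r$, with total order at most $r$. For $\e$ small their sum is at most $A(z^-)/4+C$.

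\smallskip
\emph{The case $m\geq1$.} Write $G_z(u,v)=(g(u)+O(v),E(u)v+O(v^2))$. The part of degree $m$ in~\eqref{e.invariance} is
$$\Theta_{z,m}(u)[v]=DH_z\big(\Theta_{z^-,0}(g(u))\big)\,\Theta_{z^-,m}(g(u))[E(u)v]+R_z(u)[v],$$
where $R_z$ involves only lower degrees and is uniformly smooth by induction. Hence
$$A(z)\leq C_m2^{-r}A(z^-)+C_{m,r}\big(\|\Theta_{z^-,m}\|_{C^{r-1}}+1\big),$$
with $C_m$ independent of $r$.

For any $\eta>0$, a fixed compact part of $W^s(\gamma)$ meets every local unstable disc of $K$ in an $\eta$-dense set. For $z\in K_0$ these intersections are homoclinic points. So $(*)$ gives
$$\|\Theta_{z,m}\|_{C^0}\leq C_\eta+\eta\|\Theta_{z,m}\|_{C^1}.$$
We also have $\|\Theta_{z,m}\|_{C^{r-1}}\leq\e A(z)+C_\e\|\Theta_{z,m}\|_{C^0}$. Choosing $\eta$ after $\e$, we get $\|\Theta_{z,m}\|_{C^{r-1}}\leq2\e A(z)+C$. Taking $r$ large and then $\e$ small proves~\eqref{e.recursion}.
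\end{proof}

\subsection{End of the proof}
Let $\Pi^r_z$ be the Taylor polynomial of degree $r$ defined by $\Theta(z)$, and let $\Theta^m$ denote the jet $\Theta$ truncated at order $m$. We check Whitney's conditions: for $m\leq r$ and close points $z,\tilde z\in K_0$ in a common cross-section,
\begin{equation}\label{e.whitney}
\big|j^m\Pi^r_z(\tilde z)-\Theta^m(\tilde z)\big|\leq C_r\,d(z,\tilde z)^{r+1-m}.
\end{equation}
By Lemma~\ref{l.bounds}, it is enough to consider $r$ large compared to $m$, and distances which are small depending on $r$.

Suppose first that the two points lie on a common local stable disc. Iterate them by Poincar\'e maps of a fixed large time, so that the distances $d_n$ between their images $z_n,\tilde z_n$ satisfy $d_n\leq2^{-n}d_0$. Let $\delta_n$ be the left side of~\eqref{e.whitney} for $(z_n,\tilde z_n)$.

The polynomials $\Pi^r_{z_n}$ are uniformly bounded, and they conjugate the Poincar\'e maps up to order $r$. For $d_0$ small, their $m$-jets at $\tilde z_n$ lie in a bounded set independent of $r$. Therefore
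$$\delta_n\leq C_m\delta_{n+1}+C_r\,d_n^{r+1-m},$$
with $C_m$ independent of $r$. For large $n$ the two points lie in the local stable manifold of $\gamma$, where both jets come from the identity in the linear charts. So $\delta_n=O(d_n^{r+1-m})$ as $n\to\infty$. If $2^{r+1-m}>2C_m$, iterating the inequality proves~\eqref{e.whitney}.

The same argument, run backwards, applies to points on a common unstable disc. Two arbitrary close points are joined through their local product, which belongs to $K_0$ and lies at distance $O(d(z,\tilde z))$ from both. This gives~\eqref{e.whitney} in general.

The jets thus extend continuously to $K\cap N$ and satisfy Whitney's conditions there. By Whitney's extension theorem~\cite{W}, they are locally the jets of a $C^\infty$ map $N\to N'$, which coincides with $h$ on $K\cap N$. Lemma~\ref{l.bounds} also applies to $h^{-1}$ and to the inverse jets, so the derivative of this map is invertible on $K\cap N$. Theorem~\ref{t.B} is proved. \qed

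\begin{thebibliography}{LPYYZ}
\small

\bibitem[BDKL]{BDKL} P. B\'alint, J. De Simoi, V. Kaloshin and M. Leguil, Marked length spectrum, homoclinic orbits and the geometry of open dispersing billiards. \emph{Comm. Math. Phys.} 374 (2020).

\bibitem[BdL]{BdL} C. Bonatti and A. da Luz, Star flows and multisingular hyperbolicity. \emph{J. Eur. Math. Soc.} 23 (2021).

\bibitem[BDP]{BDP} C. Bonatti, L. J. D\'iaz and E. R. Pujals, A $C^1$-generic dichotomy for diffeomorphisms: weak forms of hyperbolicity or infinitely many sinks or sources. \emph{Ann. of Math.} 158 (2003).

\bibitem[BGV]{BGV} C. Bonatti, N. Gourmelon and T. Vivier, Perturbations of the derivative along periodic orbits. \emph{Ergodic Theory Dynam. Systems} 26 (2006).

\bibitem[BPV]{BPV} C. Bonatti, A. Pumari\~no and M. Viana, Lorenz attractors with arbitrary expanding dimension. \emph{C. R. Acad. Sci. Paris} 325 (1997).

\bibitem[CLYZ]{CLYZ} S. Crovisier, A. da Luz, D. Yang and J. Zhang, On the notions of singular domination and (multi-)singular hyperbolicity. \emph{Sci. China Math.} 63 (2020). Numbering as in the arXiv version.

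\bibitem[CY]{CY} S. Crovisier and D. Yang, Robust transitivity of singular hyperbolic attractors. \emph{Math. Z.} 298 (2021).

\bibitem[dlL]{dlL} R. de la Llave, Smooth conjugacy and S-R-B measures for uniformly and non-uniformly hyperbolic systems. \emph{Comm. Math. Phys.} 150 (1992).

\bibitem[GRH]{GRH} A. Gogolev and F. Rodriguez Hertz, Smooth rigidity for very non-algebraic expanding maps. \emph{J. Eur. Math. Soc.} 25 (2023).

\bibitem[GW]{GW} J. Guckenheimer and R. F. Williams, Structural stability of Lorenz attractors. \emph{Publ. Math. IH\'ES} 50 (1979).

\bibitem[I]{I} Yu. S. Ilyashenko, Topology of phase portraits of analytic differential equations on a complex projective plane. \emph{Trudy Sem. Petrovsk.} 4 (1978).

\bibitem[LPYYZ]{LPYYZ} M. Li, M. J. Pacifico, F. Yang, J. Yang and R. Zheng, Entropy and unstable dimension of singular hyperbolic chain recurrence classes. arXiv:2612.40923.

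\bibitem[N]{N} I. Nakai, Separatrices for non solvable dynamics on $\mathbb C,0$. \emph{Ann. Inst. Fourier} 44 (1994).

\bibitem[P]{P} J. Palis, A differentiable invariant of topological conjugacies and moduli of stability. \emph{Ast\'erisque} 51 (1978).

\bibitem[Se]{Se} G. R. Sell, Smooth linearization near a fixed point. \emph{Amer. J. Math.} 107 (1985).

\bibitem[SGW]{SGW} Y. Shi, S. Gan and L. Wen, On the singular-hyperbolicity of star flows. \emph{J. Mod. Dyn.} 8 (2014).

\bibitem[St]{St} S. Sternberg, On the structure of local homeomorphisms of Euclidean $n$-space, II. \emph{Amer. J. Math.} 80 (1958).

\bibitem[W]{W} H. Whitney, Analytic extensions of differentiable functions defined in closed sets. \emph{Trans. Amer. Math. Soc.} 36 (1934).

\end{thebibliography}

\end{document}
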